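\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Approximation schemes for buy-at-bulk network design\\ in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Euclidean buy-at-bulk problem, goods are shipped from sources to
sinks through a network of straight links, whose junctions may be placed
anywhere. A link carrying $x$ units costs $f(x)$ per unit length, where
$f$ is nondecreasing and subadditive. The problem contains the Euclidean
Steiner tree problem and is therefore NP-hard. For polynomially bounded
total supply, a quasi-polynomial-time approximation scheme has been known
since 2009. We give (1) a polynomial-time approximation scheme (PTAS) for
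the same setting in the plane, for every such $f$ and any number of
sources and sinks; and (2) a PTAS for the Euclidean bipartite TSP, in
which the tour must alternate between red and blue points. The first
result covers arbitrary cable types, as well as the concave costs of
branched transport. Both follow from one structural theorem, which
reduces the description of the flow across a cut to a logarithmic number
of bits while keeping all supplies and demands exact.
\end{abstract}

\section{Introduction}

A utility has to pipe water from its wells to a number of towns. Pipes
may be laid and joined anywhere. A wide pipe costs less than two narrow
ones of the same total capacity, so it pays to collect the flow into
trunk lines, even at the price of detours. The utility wants the cheapest
network that serves every town. If a pipe's price is independent of its
capacity, and there is one well, this is the Euclidean Steiner tree
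problem, which is NP-hard~\cite{GGJ}. If the price is proportional to the
capacity, it is the transportation problem. The general case, with an
arbitrary economy of scale, is the {\em Euclidean buy-at-bulk problem}.

\paragraph{Related Work.}
Networks with flow-dependent costs in the plane go back to
Gilbert~\cite{Gi}. With the cost $f(x)=x^\alpha$, $0<\alpha<1$, the
problem is studied in analysis under the name {\em branched
transport}~\cite{Xia,BCM}. Salman et al.~\cite{SCRS} began the study of
approximation algorithms for the version in which capacity is bought in
cables of given types. In general metrics, tree embeddings give a
logarithmic ratio~\cite{AA,FRT}, and constant ratios are known for a
single sink~\cite{GMM,GR}.

In the plane, the Steiner tree problem has a PTAS, by the methods of
Arora~\cite{Ar} and Mitchell~\cite{Mi}. Czumaj, Czyzowicz,
G\c{a}sieniec, Jansson, Lingas and \.Zyli\'nski~\cite{CCG} obtained
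quasi-polynomial-time schemes for the basic variants of the geometric
buy-at-bulk problem with polynomial total demand. Theirs is the closest
earlier work. To our knowledge it has remained open whether polynomial
time is possible for general cable types, even with one sink. Friggstad
et al.~\cite{FGM} recently gave a PTAS for Euclidean capacitated vehicle
routing. There the goods stay on their vehicle, whereas here they may be
regrouped at every junction.

For the bipartite TSP, Anily and Hassin~\cite{AH} gave the ratio $5/2$,
and Chalasani and Motwani~\cite{CM} the ratio $2$. Baltz and
Srivastav~\cite{BS} studied the Euclidean case and gave tight examples
for the known algorithms. We know of no earlier PTAS for it.

A related device appears in the scheme of Dumitrescu and Mitchell~\cite{DM} for
the TSP with disk neighborhoods. The usual bridge along a cut, the
$m$-span, does not tell a subproblem which of the disks on its boundary
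it must visit. They add a second span that takes care of all but a few of
these disks, and they charge it to a separate account, which is bounded
by a packing argument. Our construction is analogous, with numbers in place of disks:
we write the amounts crossing a cut in a suitable number system, and give
each digit its own span and its own account.

\paragraph{Summary of Our Results.}
\begin{description}
\item[(1)] We give a deterministic $(1+\eps)$-approximation algorithm for
the buy-at-bulk problem in the plane, with running time
$(nU/\eps)^{O(1/\eps^2)}$, where $n$ is the number of terminals and $U$
is the total supply (Corollary~\ref{cor:bab}). Flow may be split, and any
fixed number of commodities is allowed. This is a PTAS when $U$ is
polynomially bounded, as assumed in~\cite{CCG}.
\item[(2)] For branched transport we allow arbitrary real masses, in time
polynomial in $n$ and the spread of the terminals
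(Corollary~\ref{cor:branched}).
\item[(3)] We give a PTAS for the bipartite TSP in the plane
(Theorem~\ref{thm:btsp}).
\end{description}

\paragraph{Preliminaries.}
Fix a number $K$ of commodities. An instance consists of $n$ distinct
points, the {\em terminals}. Each terminal $p$ has a {\em supply box}
$S(p)\subset\Z^K$, a product of integer intervals. Negative supply is
demand, and an interval $[-a,0]$ describes a sink of capacity $a$.

A {\em network} is a finite multigraph whose vertices are points of the
plane and include the terminals. The other vertices are {\em Steiner
points}. Each edge $e$, or {\em link}, is a segment of length $|e|$ with
an orientation and a flow $x_e\in\Z^K$; reversing the orientation negates
the flow. Links may cross or overlap without interacting. The network is
{\em feasible} if the net outflow lies in $S(p)$ at each terminal $p$ and
is zero at each Steiner point. We assume that a feasible network exists.
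The {\em cost} of a network is $\sum_e |e|\,F(x_e)$. Here $F$ satisfies
the following conditions for a fixed $\kappa\ge1$, where ${\bf e}_k$ is
the $k$th unit vector.
\begin{description}
\item[(F1)] $F(0)=0$, $F(-x)=F(x)$, and $F(x+y)\le F(x)+F(y)$.
\item[(F2)] Each function $f_k(t)=F(t{\bf e}_k)$ is nondecreasing for
$t\ge0$, with $1\le f_k(1)\le\kappa$ and $f_k(|x_k|)\le\kappa F(x)$.
\end{description}
Thus $1/\kappa\le F(x)\le\kappa\|x\|_1$ for $x\ne0$. By (F1), the sum of
two flows costs at most the sum of their costs. A network has {\em size}
at most $N$ if it has at most $N$ vertices and $N$ links, and all flow
entries are at most $N$ in absolute value.

The {\em buy-at-bulk problem} is the case $F(x)=f(\|x\|_1)$, where $f$ is
nondecreasing and subadditive, $f(0)=0$, and, after scaling, $f(1)=1$. The
{\em total supply} $U$ is the sum of the positive upper ends of all supply
intervals. We may cut these intervals down to $[-U,U]$. In the cable
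model, $f(x)$ is the least price of a multiset of cables of total
capacity at least $x$, and is tabulated by the usual knapsack recursion.

For $K=1$, fractional flows give no advantage in the two standard models.
For cables of integer capacity this follows from the integrality of
network flows. For concave $f$, once the links and their directions are
fixed, the cost is minimized at a vertex of the flow polyhedron, which is
integral.

We count operations on real numbers, including square roots and rounding,
and evaluations of $F$ at unit cost. Constants hidden in $O(\cdot)$ depend
only on $K$ and $\kappa$, and $0<\eps\le1/2$ throughout.

\paragraph{Outline of the Paper.}
Section~\ref{sec:steiner} bounds the number of Steiner points by an area
argument. Section~\ref{sec:ptas} contains the structural theorem and the
approximation scheme. Section~\ref{sec:tours} treats the bipartite TSP,
and Section~\ref{sec:conclusion} lists some open questions.

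\section{The Number of Steiner Points}
\label{sec:steiner}

With cable costs, the best network need not be a forest, and streams may
split and rejoin many times. Before rounding to a grid, we therefore show
that polynomially many Steiner points suffice. The proof uses Maxwell's
reciprocal figure of a system of forces~\cite{Ma}. Inequality
(\ref{eq:area}) below is a discrete form of an estimate of
Serre~\cite{Se}.

\begin{proposition}
\label{prop:steiner}
Every buy-at-bulk instance has a feasible network with $O(n^2U^3/\eps)$
Steiner points whose cost is at most $1+\eps$ times the infimum over all
feasible networks. Its size is polynomial in $n$, $U$ and $1/\eps$.
\end{proposition}

\begin{proof}
Let $c(M)$ be the infimum of the costs of feasible networks with at most
$M$ Steiner points. Without raising the cost, we may merge parallel
links, cancel directed cycles in each commodity, delete links without
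flow, and project all vertices onto the convex hull of the terminals.
The flow then decomposes into at most $U$ simple paths of value one.
There are finitely many such graphs with flows, so $c(M)$ is attained, by
a network of polynomial size. We prove that, for $M\ge1$,
\begin{equation}
\label{eq:step}
c(M-1)\le\left(1+\frac{288\,n^2U^3}{M^2}\right)c(M).
\end{equation}
This gives $c(M_0)\le\exp(288n^2U^3/M_0)\,c(M)$ for all $M\ge M_0$, and
the proposition follows.

Assume $c(M-1)>c(M)$, and take a minimizer of the above form. It has $M$
Steiner points, none of them isolated, and no two of its vertices
coincide. Give link $e$ the weight $w_e=F(x_e)\ge1$. By the path
decomposition, the weights at any vertex sum to at most $2U$. Let
$u_{v,e}$ be the unit vector from $v$ along $e$. Optimality of the
position of a Steiner point $v$ gives
\begin{equation}
\label{eq:balance}
\sum_{e\ni v}w_e\,u_{v,e}=0.
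\end{equation}
Attach to each terminal a ray of weight at most $2U$ so that
(\ref{eq:balance}) holds there too. The rays have total weight at most
$\Lambda=2nU$.

Consider the arrangement of all links and rays, adding weights where they
overlap. Every vertex of the arrangement is balanced. Hence we can assign
a vector $g$ to each face so that crossing an edge of weight $w$, in the
direction of its unit normal $\nu$, adds $w\nu$ to $g$. The jumps are
normal and positive, so $g$ is the gradient of a convex piecewise linear
function $\psi$. Any two unbounded faces have values of $g$ at most
$\Lambda$ apart. The first coordinate of $g$ is monotone along horizontal
lines, and the second along vertical lines. Therefore all values of $g$
lie in a square of side $\Lambda$.

For a Steiner point $v$, let $\theta_v$ be the largest sine of an angle
between two links at $v$. The subdifferential of $\psi$ at $v$ is a convex
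polygon. For each link at $v$, it has a side of length at least $1$
perpendicular to that link. So it has a side of length at least $1$ and a
point at distance at least $\theta_v$ from the line of that side, and its
area is at least $\theta_v/2$. Subdifferentials at distinct points have
disjoint interiors, whence
\begin{equation}
\label{eq:area}
\sum_v\theta_v\le2\Lambda^2=8n^2U^2.
\end{equation}
If $\ell_v$ is the length of the shortest link at $v$, then also
$\sum_v\ell_v\le2c(M)$. Some Steiner point $v$ thus has both
$\theta_v\le24n^2U^2/M$ and $\ell_v\le6c(M)/M$.

Merge $v$ into the other end of its shortest link. A link at $v$ of
length $t\ge\ell_v$, making an angle $\varphi$ with the shortest link,
gets length at most
$$|t-\ell_v\cos\varphi|+\ell_v|\sin\varphi|
\le t-\ell_v\cos\varphi+\ell_v\theta_v.$$
By (\ref{eq:balance}), the cosine terms cancel in the weighted sum. The
cost rises by at most $2U\ell_v\theta_v$, which proves (\ref{eq:step}).
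\end{proof}

\section{A PTAS for Subadditive Costs}
\label{sec:ptas}

A dynamic program over a dissection of the plane must tell each
subproblem how much flow crosses its boundary, and where. Moving the
crossings to logarithmically many portals is cheap. However, recording an
amount at each portal leads to quasi-polynomially many subproblems. We
cannot in general merge the crossings into a constant number, as one does
for Steiner trees, since merging saves nothing where $f$ is linear. Nor
can we simply round the amounts, since large supplies and demands may
cancel and leave a small difference that is expensive to ship.

We therefore keep the amounts exact, and reroute the flow so that they
become easy to write down. Each amount is split into digits, a new digit
beginning whenever $f$ doubles. Crossings with the same digit position
then have comparable costs, and a span along the cut can collect their
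remainders in a constant number of places. A digit may have many bits,
but all digits together have only logarithmically many. What is left at
the other crossings is a sign, and there are few enough signs to record.

Let $N\ge2$ bound $n$ and the absolute values of the ends of all supply
intervals. Fix any feasible network $\nu^*$ of size at most $N$, and let
$c^*$ be its cost. Put $r=\lceil1/\eps\rceil$.

\paragraph{Rounding.}
Delete from $\nu^*$ all links without flow and all components without
terminals. If no component contains two terminals, the empty network is
feasible. Otherwise let $\lambda$ be the largest distance between two
terminals of one component, so that $c^*\ge\lambda/\kappa$. The algorithm
tries all $O(n^2)$ possible values of $\lambda$. Scale so that
$\lambda=N^2/\eps$.

Join two terminals if they are at distance at most $\lambda$, and call the
resulting classes {\em groups}. Each component of $\nu^*$ serves one
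group, and we solve the groups separately. Projecting these components
onto the bounding box of their group does not raise the cost. After a
translation, this box lies in $(0,L)^2$, where $L=O(N^3/\eps)$ is a power
of two.

Move every vertex to the center of a unit grid cell containing it. The
supply box of a center is the sum of the boxes of the terminals moved to
it, or $\{0\}$ if there are none. This adds $O(N^2)$ to the cost.
Conversely, a solution for the centers yields a solution for the
terminals at an extra cost of $O(N^2)$, by linking each terminal to its
center. Both bounds are totals over all groups, and $N^2=O(\eps c^*)$.
From now on we consider one group. Let $\nu_1$ be its rounded network and
$c_1$ the cost of $\nu_1$.

\paragraph{The grid graph.}
A {\em shift} is a pair $a,b\in\{0,\ldots,L-1\}$. Its {\em squares} are
obtained from the root $[-a,2L-a]\times[-b,2L-b]$ by repeated quartering,
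down to unit cells. A vertical grid line $x=i$ interior to the root has
{\em order} $s$ if $s$ is the largest power of two dividing $i+a$.
Horizontal lines are treated likewise. A line of order $s$ is divided into
{\em pieces} of length $s$, the sides of the squares of side $s$ along it.
Every side of a square lies in a piece or on the boundary of the root. For
a uniformly random shift, a fixed grid line meeting $(0,L)^2$ satisfies
\begin{equation}
\label{eq:order}
\Pr[\text{the order is }s]\le1/s,\qquad s=1,2,4,\ldots,L.
\end{equation}

Divide each side of each unit cell into $r$ equal parts, and call the
$r-1$ division points {\em gates}. The nodes of the graph $G$ are the
gates, the lattice points, and the cell centers in the root. Each cell has
its own complete graph on its center and its $4r$ boundary nodes. In
particular, consecutive nodes of an interior grid line are joined by two
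parallel edges, one in each adjacent cell. A flow on $G$ is a network, and
it is feasible if it respects the supply boxes of the centers and is
conserved elsewhere.

The {\em interface} of a square $C$ under a flow is the function that
assigns to each node $z$ on the boundary of $C$ the net amount entering
$z$ along edges of the cells of $C$.

\paragraph{Digits and spans.}
Fix a commodity $k$ and write $f=f_k$. Let $Y$ be the least power of two
exceeding $N^2$. Put $X_0=1$. Given $X_j<Y$, let $X_{j+1}$ be the least
power of two $X\in(X_j,Y]$ with $f(X)\ge2f(X_j)$, or $Y$ if there is none.
The sequence ends with $X_J=Y$. Write $w_j=f(X_j)$. Since
$f(X_{j+1}/2)<2w_j$ and $f$ is subadditive,
\begin{equation}
\label{eq:w}
w_{j+1}\le4w_j\quad(j\le J-1),\qquad\qquad
w_{j+1}\ge2w_j\quad(j\le J-2).
\end{equation}
An integer $v$ with $|v|<Y$ has a unique expansion $v=\sum_{j<J}v_j$ in
which $v_j$ is a multiple of $X_j$, $|v_j|<X_{j+1}$, and $v_jv\ge0$. We
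call $v_j$ the {\em $j$th digit} of $v$.

Let $y$ be an integer vector on the gates of a grid line, with
$\|y\|_1<Y$. For a piece $I$, or for the whole line, put
$\Phi(I)=\sum_{z\in I}f(|y(z)|)$. Let $t_j(I)$ be the number of gates of
$I$ at which the $j$th digit of $y$ is nonzero. At such a gate
$f(|y(z)|)\ge w_j$, so (\ref{eq:w}) gives the packing bounds
\begin{equation}
\label{eq:pack}
t_j(I)\,w_j\le\Phi(I),\qquad\qquad\sum_{j<J}t_j(I)\,w_j\le2\Phi(I).
\end{equation}
Suppose that $I$ is a piece of length $s$. List its gates with nonzero
$j$th digit in order, and break the list at every gap longer than $s/r$.
This leaves at most $r$ {\em runs}. The {\em $j$-span} $\sigma_j(I)$ is
the union of the segments joining the first and last gate of each run. We
denote its length by $|\sigma_j(I)|$.

Put $m=r(1+\log_2L)$. Divide $I$ into $m$ equal parts, and choose one
gate, a {\em portal}, in each part that contains a gate. An integer vector
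on the gates of $I$ is {\em succinct} if, for some $j_0\in\{0,\ldots,J\}$,
it is a sum of the following terms, all supported on portals:
\begin{description}
\item[(a)] $X_{j_0}q$, where $q$ is an integer vector with
$\|q\|_1\le3m$;
\item[(b)] a single entry in $[0,X_{j_0})$ at the last portal;
\item[(c)] for each $j=j_0+i<J$ with $0\le i\le\log_2m$, a vector
$X_{j+1}q_j$, where $q_j$ is integral and $\|q_j\|_1\le m/2^i$, together
with $r$ single entries, each a multiple of $X_j$ in $[0,X_{j+1})$.
\end{description}
A succinct vector has $\ell_1$-norm at most $4m^2Y$. Put $B=6m^2Y$.

An interface of a square is {\em succinct} if three conditions hold. On
the gates of each side, and for each commodity, it is plus or minus the
restriction of a succinct vector of the piece containing that side (on
the boundary of the root it is zero). At the four corners its entries are
at most $2B$ in absolute value. At all other lattice points it is zero.

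\begin{lemma}
\label{lem:count}
A square has $(N/\eps)^{O(1/\eps^2)}$ succinct interfaces, and they can be
listed within the same time bound.
\end{lemma}

\begin{proof}
It suffices to count the succinct vectors of one piece for one commodity.
There are at most $\binom{2m+t}{t}$ vectors in $\Z^m$ of $\ell_1$-norm at
most $t$. Hence $j_0$ and the terms (a) and (b) can be chosen in
$(J+1)2^{O(m)}Y$ ways. The vectors $q_j$ can be chosen in at most
$$\prod_{i\ge0}\bigl(e\,(2^{i+1}+1)\bigr)^{m/2^i}=2^{O(m)}$$
ways. For the single entries in (c), the product over $j$ telescopes:
$$\prod_j\left(m\,\frac{X_{j+1}}{X_j}\right)^r\le m^{r(1+\log_2m)}\,Y^r.$$
Finally, $r=O(1/\eps)$, $m=O(\eps^{-1}\log(N/\eps))$ and $Y\le2N^2$.
\end{proof}

\begin{theorem}
\label{thm:structure}
For some shift there is a feasible flow on $G$, of cost at most
$(1+O(\eps))c_1$, whose entries are at most $B$ in absolute value and
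under which every square has a succinct interface.
\end{theorem}

\begin{proof}
We first put $\nu_1$ on $G$. A link $e$ of $\nu_1$ joins two centers, so
it crosses at most $\sqrt2\,|e|$ grid lines, each once. If it passes
through a lattice point, order the two crossings there arbitrarily.
Replace each crossing by a gate at distance at most $1/r$ on the cell side
being crossed. This turns $e$ into a path of $G$ of length at most
$(1+3/r)|e|$. The sum of these path flows is a feasible flow $h$, of cost
at most $(1+3/r)c_1$. It has entries of absolute value at most $N^2$,
avoids the lattice points, and does not depend on the shift.

For a gate $z$, let $y(z)\in\Z^K$ be the net amount that $h$ carries
through $z$, to the right or upwards. By (F1),
$\sum_zF(y(z))\le\sqrt2\,c_1$. On each grid line $\ell$, each component
$y_k$ has $\ell_1$-norm at most $N^2<Y$. Writing $\Phi_k$ for the function
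$\Phi$ of $y_k$, we get from (F2)
\begin{equation}
\label{eq:total}
\sum_{\ell}\sum_{k=1}^K\Phi_k(\ell)\le\sqrt2\,K\kappa\,c_1.
\end{equation}

We now change the crossing amounts, one piece and one commodity at a
time, and drop the index $k$. A {\em move} transfers an integer amount $v$
from one gate of the piece to another. If the gates are at distance $d$,
its {\em price} is $f(|v|)\,d$.

\begin{lemma}
\label{lem:key}
On a piece $I$ of length $s$, the vector $y$ can be made succinct by moves
of total price at most
$$\frac{21\,s}{m}\,\Phi(I)+4\sum_{j<J}w_j\,|\sigma_j(I)|.$$
\end{lemma}

\begin{proof}
We use one operation, a {\em sweep with modulus $X$}. Suppose that gates
$z_1,\ldots,z_p$, in this order, hold amounts $v^{(1)},\ldots,v^{(p)}$.
Let $\rho_i\in[0,X)$ be the residue of $v^{(1)}+\cdots+v^{(i)}$ modulo
$X$, and for each $i<p$ move $\rho_i$ from $z_i$ to $z_{i+1}$. The price
is at most $f(X)\,|z_1z_p|$. Afterwards $z_i$ holds
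$$v^{(i)}+\rho_{i-1}-\rho_i=X\,q(z_i),\qquad
q(z_i)\in\Z,\quad|q(z_i)|<|v^{(i)}|/X+1,$$
and $z_p$ holds the {\em remainder} $\rho_p$ in addition.

Write $\Phi=\Phi(I)$. Let $j_0$ be the least $j\le J$ with
$w_j\ge\Phi/m$, or $j_0=J$ if there is none. We treat the digits below
$j_0$ together, and the others one at a time.

\medskip\noindent{\em Low digits.}
If $j_0=0$ there are none, so let $j_0\ge1$ and put $X=X_{j_0}$. Then
$w_{j_0-1}<\Phi/m$, so $f(X)\le4\Phi/m$ by (\ref{eq:w}). Let $u(z)$ be the
sum of the digits of $y(z)$ with index below $j_0$. Then $|u(z)|<X$ and
$|u(z)|\le|y(z)|$.

We claim that $\|u\|_1\le2mX$. If $j_0=J$, this holds because
$\|y\|_1<Y$. Otherwise $f(X)\ge\Phi/m$. For $0<v<X$, subadditivity gives
$f(X)\le\lceil X/v\rceil f(v)\le2Xf(v)/v$. Summing over the gates,
$\|u\|_1\le2X\Phi/f(X)\le2mX$, as claimed.

Move each $u(z)$ to the portal of its part, at total price at most
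$s\Phi/m$. Then sweep all portals with modulus $X$, at price at most
$sf(X)\le4s\Phi/m$. The result has the form (a) plus (b), since
$\|q\|_1\le\|u\|_1/X+m\le3m$.

\medskip\noindent{\em High digits.}
Let $j=j_0+i<J$ with $i\ge0$. Here $w_{j_0}\ge\Phi/m$, so (\ref{eq:w}) and
(\ref{eq:pack}) give $t_j(I)\le m/2^i$. In particular, there is nothing to
do if $i>\log_2m$. Otherwise sweep the $j$th digits of each run with
modulus $X_{j+1}$, at total price at most $4w_j|\sigma_j(I)|$. Each of the
$t_j(I)$ gates is left with $0$ or $\pm X_{j+1}$. Each of the at most $r$
runs also leaves one remainder, a multiple of $X_j$ in $[0,X_{j+1})$.

Move all these amounts to the portals of their parts. There are at most
$2t_j(I)$ of them, and each move has price at most $4w_js/m$. The result
has the form (c). By (\ref{eq:pack}), these last moves have total price at
most $16s\Phi/m$ over all $j$.
\end{proof}

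Let $y'$ be the vector given by Lemma~\ref{lem:key}. Extend $y$ and $y'$
by zero to the lattice points of $I$. For consecutive nodes $z,z^+$ of
$I$, put
$$\tau(z)=\sum_{z'\le z}\bigl(y(z')-y'(z')\bigr).$$
Add a flow of $\tau(z)$ from $z$ to $z^+$ on the edge to the left of (or
below) the line, and a flow of $-\tau(z)$ on the parallel edge on the
other side. Do this for all pieces and commodities.

The added flows cancel in pairs, so the new flow is feasible. Its entries
are at most $N^2+Y+4m^2Y\le B$ in absolute value. The amount entering a
gate $z$ from the left (or from below) has changed from $y(z)$ to $y'(z)$,
and the amount entering from the other side is $-y'(z)$.

Now let $z$ be a lattice point in the interior of a side of a square $C$.
The two edges of $C$ at $z$ along that side carry the same added flow, one
into $z$ and one out of it. The two parallel edges of $C$ at $z$
perpendicular to the side carry opposite flows. So the interface of $C$ is
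zero at $z$. At a corner of $C$, at most two edges of $C$ carry flow.
Hence all interfaces are succinct.

It remains to bound the added cost. The amount $\tau(z)$ is the signed sum
of the moves that pass over the segment $zz^+$. By subadditivity, the
added cost is at most twice the total price of all moves.

Choose the shift at random, and fix a line $\ell$ and a commodity. By
(\ref{eq:order}), the order of $\ell$ has expectation at most
$1+\log_2L$. The first terms in Lemma~\ref{lem:key}, summed over the
pieces of $\ell$, thus have expectation at most $21\Phi(\ell)/r$.

Each span is charged to the crossings of its own digit. Consider two gates
at distance $\gamma$ that are consecutive among the gates of $\ell$ with
nonzero $j$th digit. The gap between them can belong to a $j$-span only if
the order of $\ell$ is at least $r\gamma$. By (\ref{eq:order}), this has
probability at most $2/(r\gamma)$. The gap therefore contributes at most
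$4w_j\gamma\cdot2/(r\gamma)=8w_j/r$ in expectation. There are at most
$t_j(\ell)$ such gaps, so by (\ref{eq:pack}) the second terms have
expected sum at most $16\Phi(\ell)/r$.

By (\ref{eq:total}), the expected added cost is at most
$74\sqrt2\,K\kappa\,c_1/r=O(\eps)c_1$. Some shift does at least as well.
\end{proof}

\begin{theorem}
\label{thm:main}
Fix $K$ and $\kappa$. Given $\eps$, $N$, and an instance in which $F$
satisfies {\rm(F1)} and {\rm(F2)}, and in which $N$ bounds $n$ and the
supplies, one can compute in time $(N/\eps)^{O(1/\eps^2)}$ a feasible
network whose cost is at most $1+\eps$ times the cost of every feasible
network of size at most $N$, provided that there is one.
\end{theorem}

\begin{proof}
For each value of $\lambda$, each group, and each of the $L^2$ shifts, we
run a dynamic program. A subproblem is specified by a square $C$ and a
succinct interface $\beta$ of $C$. Its value is the least cost of a flow
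on the edges of $C$ such that:
\begin{description}
\item[(i)] the flow is feasible at all nodes interior to $C$, and its
entries are at most $B$ in absolute value;
\item[(ii)] the interface of $C$ is $\beta$, and the interfaces of all
squares contained in $C$ are succinct.
\end{description}
A unit cell has $O(r^2)$ edges, so we can try all $B^{O(r^2)}$ flows on
it. For a larger square, we try all succinct interfaces
$\beta_1,\ldots,\beta_4$ of its four children that, when extended by zero,
satisfy $\beta_1+\cdots+\beta_4=\beta$. We take the least sum of the four
values. This is correct because the children partition the edges of $C$,
and the equation expresses both the prescribed interface and conservation
at the nodes between the children.

There are $O(L^2)$ squares, so Lemma~\ref{lem:count} gives the running
time. The subproblem consisting of the root and $\beta=0$ yields a
feasible flow whenever its value is finite. For each group we keep the
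best shift and link the terminals to their centers. We output the best
result over all $\lambda$ for which every group was solved. For the
correct $\lambda$, Theorem~\ref{thm:structure} and the rounding estimates
bound the cost by $(1+O(\eps))c^*$. Now replace $\eps$ by a suitable
constant fraction of itself.
\end{proof}

\begin{corollary}
\label{cor:bab}
For any fixed number of commodities, the buy-at-bulk problem in the plane
has a deterministic $(1+\eps)$-approximation algorithm with running time
$(nU/\eps)^{O(1/\eps^2)}$.
\end{corollary}

\begin{proof}
The function $F(x)=f(\|x\|_1)$ satisfies (F1) and (F2) with $\kappa=1$.
Apply Proposition~\ref{prop:steiner} and Theorem~\ref{thm:main}, both with
$\eps/3$, taking for $N$ the size bound of the proposition.
\end{proof}

\paragraph{Comparison with Earlier Schemes.}
The shifted dissection and the portals are Arora's~\cite{Ar}. Bridges
along cuts are Mitchell's~\cite{Mi}, and the use of a further span with
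its own packing bound also appears in~\cite{DM}. Our way of charging a gap
between neighboring crossings is close to that of Kisfaludi-Bak, Nederlof
and W\k{e}grzycki~\cite{KNW}. Spending a constant number of bits on each
of logarithmically many portals goes back to Arora, Raghavan and
Rao~\cite{ARR}, who did so for distances to facilities. The new elements
are the number system adapted to $f$ and the sweeps, which give such an
encoding for exact flows.

\subsubsection*{Real Masses}

In branched transport, $K=1$ and $f(x)=x^\alpha$. The terminals
$p_1,\ldots,p_n$ have real supplies $\mu_1,\ldots,\mu_n$ with sum zero,
and flows are real. Let $\delta$ and $D$ be the least and greatest
distances between terminals. The ratio $D/\delta$ is the {\em spread}.

\begin{corollary}
\label{cor:branched}
For fixed $0<\alpha\le1$ and $\eps>0$, branched transport in the plane can
be approximated within $1+\eps$ in time polynomial in $n$ and the spread.
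\end{corollary}

\begin{proof}
Let $\mu=\max_i|\mu_i|>0$. In any feasible network, a flow of at least
$\mu$ crosses every circle of radius less than $\delta$ around the
terminal attaining the maximum. By subadditivity, the optimum is at least
$\mu^\alpha\delta$.

Put $u=\mu\,(\eps\delta/(nD))^{1/\alpha}$, and round each partial sum
$\mu_1+\cdots+\mu_i$ down to a multiple of $u$. This defines new supplies
with sum zero. The difference between the old and new supplies can be
shipped, in either direction, along the path $p_1p_2\cdots p_n$ with flows
less than $u$. This costs at most $nDu^\alpha=\eps\mu^\alpha\delta$.

In units of $u$, the new supplies are integers with
$U\le n(\mu/u+1)$. As $f$ is concave, integer flows suffice for them.
Apply Corollary~\ref{cor:bab}, add the path, and rescale $\eps$.
\end{proof}

\section{Alternating Tours}
\label{sec:tours}

In the bipartite TSP we are given $n$ red and $n$ blue points, all
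distinct. We seek a shortest closed polygon whose vertices are these
points and whose colors alternate. The edges of such a tour form a
transportation plan from red to blue that is also required to be
connected. We express the latter requirement by a second commodity.

\begin{theorem}
\label{thm:btsp}
The bipartite TSP in the Euclidean plane has a deterministic PTAS.
\end{theorem}

\begin{proof}
Let $K=2$. The first commodity has supply $2$ at each red point and $-2$
at each blue point. The second has supply $2n-1$ at one terminal and $-1$
at each of the others. Put
$$F(x_1,x_2)=\begin{cases}
|x_1|&\text{if }x_1\ne0,\\
2&\text{if }x_1=0\text{ and }x_2\ne0,\\
0&\text{if }x_1=x_2=0.
\end{cases}$$
Condition (F2) holds with $\kappa=2$. For (F1), the only case that needs
checking is $x_1+y_1=0$ with $x_2+y_2\ne0$. Then either $x_1=-y_1\ne0$, or
$x_1=y_1=0$ and one of $x_2,y_2$ is nonzero. In both cases
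$F(x)+F(y)\ge2$.

An alternating tour gives a feasible network of size at most $2n$ whose
cost is the length of the tour. Indeed, send one unit of the first
commodity along each edge from red to blue, and route the second commodity
along the tour. By Theorem~\ref{thm:main}, it remains to turn any feasible
network into an alternating tour no longer than its cost.

Replace each link with $x_1\ne0$ by $|x_1|$ parallel arcs in the direction
of the first commodity. Replace each link with $x_1=0$ and $x_2\ne0$ by
two opposite arcs, and delete the remaining links. The total length of the
arcs equals the cost. No proper nonempty set of terminals has total supply
zero in the second commodity. Hence all terminals lie in one weakly
connected component, and we discard the other components.

Outdegree minus indegree is $2$ at red points, $-2$ at blue points, and
$0$ elsewhere. The arcs therefore decompose into $2n$ directed walks from
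red to blue, together with some directed cycles. By connectivity, the
cycles can be spliced into the walks one at a time. Each red point starts
two walks and each blue point ends two. Viewed as edges between their
ends, the walks thus form disjoint alternating cycles that cover all
terminals.

If there is more than one such cycle, then by connectivity two walks of
different cycles share a vertex. Exchange their portions after that
vertex. Edges $pq$ and $p'q'$, with $p,p'$ red, become $pq'$ and $p'q$.
This merges the two cycles and preserves the total length. When one cycle
remains, replace each walk by the segment between its ends.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Our schemes leave the following questions unanswered.
\begin{description}
\item[(1)] Is there a PTAS in three dimensions? Both the count of portals
and the sweeps use the fact that a cut is one-dimensional.
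\item[(2)] Can the dependence on $U$ in Corollary~\ref{cor:bab} be made
polynomial in $\log U$, for every subadditive $f$?
\item[(3)] Is there a PTAS when the number of commodities is part of the
input, for example when each source has its own sink?
\item[(4)] Can the exponent in the running time be made independent of
$\eps$?
\end{description}

\end{document}
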